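\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
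\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Special divisors on curves through a CM point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a curve with Zariski dense monodromy in an orthogonal Shimura variety of dimension at least two. If it passes through a CM point, we prove that all its points on special divisors have height and discriminant bounded by a power of their degree. No degeneration is required. This applies, for instance, to the fibres of Picard number greater than one in a Lefschetz pencil through the Fermat quartic.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix an even lattice $(L,Q)$ of signature $(n,2)$ with $n\geq 2$, and put $V=L\otimes\Q$. Let $X_\Gamma$ be the quotient of the associated hermitian domain by a neat congruence subgroup $\Gamma$ of the discriminant kernel of $L$. This is a smooth variety over $\Qb$. It carries the special divisors $Z(m,\mu)$, along which Borcherds products have their zeros and poles \cite{Bo}. Bruinier showed that every infinite family of these divisors, subject to a mild condition, supports a Borcherds product of non-zero weight \cite[Theorem 1.1]{Br}. Such a family therefore meets every complete curve in $X_\Gamma$. We study the arithmetic of the intersection points.

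Let $C$ be a smooth connected curve over $\Qb$, complete or not, with a morphism to $X_\Gamma$. For $x\in C(\Qb)$ we write $h(x)$ for a Weil height attached to an ample divisor on the completion of $C$, and $d(x)$ for the degree of $x$ over a fixed number field of definition of $C$. The vectors of $L$ orthogonal to the period of $x$ form a positive definite lattice $L(x)$. It is non-zero exactly when $x$ lies on a special divisor. We call $x$ a \emph{CM point} if its Mumford--Tate group is a torus, and we make two assumptions:
\begin{enumerate}
\item The monodromy group of $C$ is Zariski dense in $\SO(V)$.
\item The curve $C$ contains a CM point.
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume \textup{(1)} and \textup{(2)}. There are constants $c,\kappa>0$ such that every $x\in C(\Qb)$ lying on a special divisor satisfies
\[
h(x)\leq c\, d(x)^\kappa\qquad\text{and}\qquad \det L(x)\leq c\, d(x)^\kappa .
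\]
\end{theorem}

\begin{remark}
Cadoret and Tamagawa proved that there are only finitely many such points of bounded degree \cite{CT}. Their argument rests on Faltings' finiteness theorems and gives no height bound. Our proof uses neither these theorems nor Roth's, although we have not computed the constants. We expect that (2) is unnecessary, but we have not been able to remove it.
\end{remark}

\begin{theorem}\label{thm:orbits}
Assume \textup{(1)} and \textup{(2)}. Only finitely many $x\in C(\Qb)$ satisfy $\operatorname{rank}L(x)\geq 2$. There are $c,\delta>0$ such that, for all square-free $m$, every other point of $C$ on $Z(m,0)$ has degree at least $c\,m^\delta$.
\end{theorem}

Suppose that $L$ represents infinitely many square-free integers. Together with \cite{Br}, Theorem \ref{thm:orbits} then gives for every $d$ a Borcherds product of non-zero weight which has no zero or pole of degree $\leq d$ on $C$, apart from a finite set independent of $d$.

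\begin{corollary}\label{cor:k3}
Let $\mathcal{X}\to C$ be a family of polarized K3 surfaces over $\Qb$ of generic Picard number $\rho_0\leq 18$. Assume that the Zariski closure of the monodromy on the generic transcendental lattice contains the special orthogonal group, and that one fibre has complex multiplication. Then there are $c,\kappa>0$ such that all fibres of Picard number $>\rho_0$ satisfy
\[
h(x)\leq c\,d(x)^\kappa,\qquad |\det \operatorname{NS}(\mathcal{X}_x)|\leq c\,d(x)^\kappa .
\]
Only finitely many fibres over $\Qb$ have Picard number $\geq\rho_0+2$.
\end{corollary}

A K3 surface of Picard number $20$ has complex multiplication. By \cite{Bea}, the corollary therefore applies to every Lefschetz pencil of quartic surfaces over $\Qb$ through the Fermat quartic. All local monodromies of such a pencil are finite. For an example with $n=2$, take a curve in $Y(1)^2$ which is not modular, has no constant coordinate, and contains a pair of singular moduli. By Theorem \ref{thm:main}, its non-CM points on the modular correspondence of level $N$ have degree $\gg N^\delta$.

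Height bounds that are polynomial in the degree go back to Andr\'e \cite[Chapter X]{An1}, who applied Bombieri's theory of $G$-functions at a point of multiplicative degeneration; see also Daw and Orr \cite{DO}. Expansions at a CM point were studied by Andr\'e \cite{An2} and Beukers \cite{Beu}. At an interior point the primes of supersingular reduction are an obstacle, and the bounds of Daw, Orr and Papas \cite{DOP} depend on their number. For special subvarieties of codimension two in the threefolds $\mathcal{A}_2$ and $Y(1)^3$, this obstacle was recently overcome by OpenAI \cite{OA} and by Papas \cite{Pa}. We take three ideas from that work, as it is described in \cite{Pa}: the use of integral traces, the treatment of one class of places at a time, and the pairing of a point with its conjugate under a local Galois element.

The pairing yields no relation when the Galois element preserves the point and its special endomorphism, up to a symmetry of the family. In \cite{Pa} a second endomorphism rules this out, but on a special divisor there is in general only one. Our new ingredient is a level structure at an auxiliary prime which excludes this case (Section \ref{sect:level}). It lets us reach codimension one in every dimension. We also give a direct proof of the interpolation statement that we need.

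The first assertion of Theorem \ref{thm:orbits} is a case of the Zilber--Pink conjecture. A preprint of OpenAI announcing an effective form of that conjecture is cited in \cite{ADEF}; we have not seen it. The intersections in Theorem \ref{thm:main} have the expected dimension, so the conjecture makes no assertion about them.

\section{Preliminaries}

We view $\Qb$ as a subfield of $\C$, and indicate conjugation by $\tau\in\Gal(\Qb/\Q)$ by a superscript. By a \emph{place} of a finite Galois extension $K'/\Q$ we mean a pair $v=(q,\iota)$, where $q$ is a place of $\Q$ and $\iota:K'\to\C_q$ is an embedding. We put $|a|_v=|\iota a|_q$ and use maximum norms for tuples. All sums over places are divided by $[K':\Q]$, so that $K'$ may be enlarged at will. The height of a tuple $a$ is $h(a)=\sum_v\log\max(1,|a|_v)$, and that of a polynomial is the height of its coefficients. Implied constants, and constants called $c$ or $\kappa$, never depend on the varying point. They may change from line to line.

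\subsection{Special endomorphisms}

We are free to replace $C$ by a finite covering, or by an open subset containing a CM point. We may thus assume that $C$ maps to a Shimura variety $\Sh$ of neat level for $\GSpin(V)$, which has a canonical model over $\Q$. We recall some facts from \cite[Sections 3 and 5]{MP1} and \cite[Section 4.1]{AGHM}.

Let $A\to\Sh$ be the Kuga--Satake abelian scheme. The lattice $L$ defines a local system $\LL\subset\End(H_1(A,\Z))$. Its $\ell$-adic completions descend to $\Q$, and so does its de Rham realization $\calV\subset\End(H_1^{\mathrm{dR}}(A))$ with the Gauss--Manin connection. The Hodge filtration is given by an isotropic line $F^1\calV=\omega$ and by $F^0\calV=\omega^\perp$. We have $u\circ u=Q(u)$, and we put
\[
\langle u,u'\rangle=2^{-n-2}\tr(u\circ u'),
\]
so that $\langle u,u\rangle=Q(u)$. The lattice $L(x)$ consists of the endomorphisms of $A_x$ whose realization lies in $\LL_x$. Over $C$ there is a polarization of $A$ for which the elements of $\LL$ are self-adjoint and $\GSpin(V)$ acts by similitudes.

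Each conjugate $C^\tau$ maps to $\Sh$ as well. It satisfies (1), as one sees from the $\ell$-adic monodromy, and $\lambda\mapsto\lambda^\tau$ is an isometry $L(x)\to L(x^\tau)$.

\begin{lemma}\label{lem:mw}
The space $L(x)\otimes\Q$ is spanned by vectors $\lambda\in L(x)$ with $Q(\lambda)\ll \max(d(x),h(x))^\kappa$.
\end{lemma}

\begin{proof}
The endomorphisms of $A_x$ are defined over a field of degree $\ll d(x)$, and the Faltings height of $A_x$ is $\ll\max(1,h(x))$. By Masser and W\"ustholz \cite{MW} (see also \cite{GR}), the discriminant of $\End(A_x)$ for the Rosati form is bounded by a polynomial in this degree and this height. Minkowski's theorem gives a basis of $\End(A_x)\otimes\Q$ consisting of endomorphisms whose norms obey a bound of the same shape. The projection $\End(H_1(A,\Q))\to\LL_\Q$ for the trace form is a morphism of Hodge structures with a fixed denominator. As $\LL$ consists of self-adjoint elements, it induces the orthogonal projection of $\End(A_x)\otimes\Q$ onto $L(x)\otimes\Q$ for the Rosati form. We apply it to the basis.
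\end{proof}

\begin{lemma}\label{lem:dr}
Assume that $\calV$ is free over $C$, and fix a basis. The coordinates of a non-zero $\lambda\in L(x)$ have height $\ll \max(1,h(x))+\log Q(\lambda)$.
\end{lemma}

\begin{proof}
By Gabber's lemma \cite{De}, a finite covering of $C$ has a regular projective model over a ring of integers to which $A$ and its dual extend as semi-abelian schemes $\calG$ and $\calG^t$. Their fibres are connected, so the Poincar\'e biextension extends uniquely to $\calG\times\calG^t$; compare \cite[Expos\'e VIII, 7.1]{SGA}. Its restriction to the first infinitesimal neighbourhood of zero in $\calG^t$ defines a vector extension of $\calG$. The Lie algebra $\calH$ of this extension is a vector bundle on the model which extends $H_1^{\mathrm{dR}}(A)$.

Pull back along the integral point defined by a lift of $x$. Then $\calG$ and $\calG^t$ become identity components of N\'eron models, to which $\lambda$ and its transpose extend. By uniqueness of the biextension, $\lambda$ preserves the lattice $x^*\calH$. At an archimedean place, $\lambda$ has operator norm $\sqrt{Q(\lambda)}$ for the Hodge metric, and this metric has moderate growth at the punctures \cite{Sch}. The coordinates of $\lambda$ are the values of fixed rational sections of $\End(\calH)^\vee$ that are regular over $C$. At each place, the logarithmic norm of these sections at $x$ is bounded by a local height of $x$ for a fixed divisor. Summing over the places gives the assertion.
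\end{proof}

\subsection{The CM point}\label{sect:cm}

Fix a CM point $o\in C(\Qb)$, and identify $\LL_o$ with $L$. Write $V=V_0\oplus V_1$, where $V_0=L(o)\otimes\Q$ and $V_1=V_0^\perp$. By \cite{Za}, the Hodge endomorphisms of $V_1$ form a CM field $E$ with $\dim_EV_1=1$, and the Mumford--Tate torus $T\subset\GSpin(V)$ of $A_o$ maps onto the norm one torus of $E$. We embed $E$ into $\Qb$ through its action on $\omega_o$.

Choose $\gamma\in T(\Q)$ whose image $\alpha\in E$ generates $E$. After scaling, $\gamma$ is an isogeny of $A_o$. It acts on $V$ by conjugation. The eigenvalues are $1$ on $V_0$ and the conjugates of $\alpha$ on $V_1$, the latter with multiplicity one. We define a quadratic form on $\calV_o$ by
\[
I(g)=\langle g,\gamma g\gamma^{-1}\rangle .
\]
It is not a multiple of $Q$. Indeed, either $V_0\neq0$ or $[E:\Q]\geq4$, and in both cases $z+z^{-1}$ takes at least two values on the eigenvalues $z$ of $\gamma$.

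The Hodge cocharacter of $T$ is defined over $E$. For it is determined by its spinor norm and its action on $V$, and this action is determined by the eigenlines of $\gamma$ for $\alpha$ and $\alpha^{-1}$.

\subsection{Places of proximity}

By a \emph{chart} we mean the following data over $\Qb$:
\begin{itemize}
\item a smooth irreducible closed subvariety $B\subset\A^s$ of dimension $r\in\{1,2\}$, a point $o\in B$, and an \'etale map $t:B\to\A^r$ with $t(o)=0$;
\item an irreducible closed subvariety $\Omega\subset\A^w$ of positive dimension, and an integrable connection on $\mathcal{O}_B^w$ whose parallel transport preserves $\Omega$.
\end{itemize}
Heights of points of $B$ are taken in $\A^s$. Let $\partial_i$ be the vector fields dual to the $dt_i$. Let $y(t)$ be the Taylor expansion at $o$ of the coordinates of $\A^s$, and let $Y(t)$ be the fundamental matrix of flat sections with $Y(0)=1$.

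Choose a finite set $S\supset\{2,\infty\}$ of places of $\Q$ outside which the chart has good reduction. Outside $S$, all partial derivatives of $y$ and $Y^{\pm1}$ at $0$ are integral. Hence, for $p\notin S$, these series have Gauss norm at most $1$ for the radius $R_p=p^{-1/(p-1)}$. For $q\in S$ choose $R_q\leq1/4$ such that they converge on a polydisc of larger radius, for every embedding. We may enlarge $S$, and decrease $R_q$ for $q\in S$.

We say that $x\in B(\Qb)\setminus\{o\}$ is \emph{close} to $o$ at $v=(q,\iota)$ if $|t(x)|_v\le R_q^2$ and $x=y(t(x))$ in $B(\C_q)$. For $u\in\Omega(\Qb)$ we then put
\[
u_v=Y(t(x))^{-1}u\in\Omega(\C_q).
\]
If $\Sigma$ is a set of places at which $x$ is close to $o$, we write
\[
\delta_\Sigma(x)=-\sum_{v\in\Sigma}\log|t(x)|_v .
\]

\begin{lemma}\label{lem:prox}
Let $r=1$, let $S$ be large enough, and let $x\neq o$ have degree at most $d$, where $d\geq2$.
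\begin{enumerate}
\item[(i)] The places outside $S$ at which $x$ is congruent to $o$, but not close to it, contribute $O(\log d)$ to the sum of the $-\log|t(x)|_v$.
\item[(ii)] If $\Sigma$ consists of all places at which $x$ is close to $o$, then $h(x)\ll\delta_\Sigma(x)+\log d$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ is congruent to $o$ at a place outside $S$ and $|t(x)|_v\leq R_p^2$, then $x=y(t(x))$ because $t$ is \'etale. So at a place as in (i) we have $1/d\ll\operatorname{ord}_p t(x)<2/(p-1)$. This forces $p\ll d$, and $\sum_{p\ll d}\log p/(p-1)\ll\log d$.

The divisor $(o)$ is ample on the completion of $B$. Outside $S$, its local height is $-\log|t(x)|_v$ if $x$ is congruent to $o$, and zero otherwise. Above $S$, it is $-\log|t(x)|_v+O(1)$ if $x$ is close to $o$, and $O(1)$ otherwise. Thus (ii) follows from (i).
\end{proof}

After passing to an affine \'etale neighbourhood $B$ of the CM point $o$, the bundle $\calV$ has an orthonormal basis. We obtain a chart in which $\Omega$ is the quadric $\Omega_1=\{Q=1\}\subset\A^{n+2}$.

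\begin{lemma}\label{lem:rel}
Let $S$ be large enough, and let the $R_q$ with $q\in S$ be small enough. Let $x$ be close to $o$ at $v=(q,\iota)$. Let $\lambda\in L(x)$ with $Q(\lambda)=m>0$, and put $u=\lambda/\sqrt m\in\Omega_1(\Qb)$.
\begin{enumerate}
\item[(i)] The value $I(u_v)$ is a rational number of height $\ll\log 2m$.
\item[(ii)] If $q=p\notin S$ and $\iota(\alpha)\in\Q_p$, then $u_v$ is orthogonal to $\omega_o$.
\end{enumerate}
\end{lemma}

\begin{proof}
We extend scalars by $\iota$; only finitely many conjugates of the fixed data occur. If $q=\infty$, parallel transport takes $\lambda$ to a vector of $\LL_o$. Its Hodge norm is $\ll\sqrt m$, since $x$ lies in a fixed compact disc. This gives (i), because $\gamma$ has a fixed denominator.

Let $q=p$ be finite. Being of CM type, $A_o$ has potentially good reduction $\bar A$. We claim that $A_x$ has the same reduction. For $p\notin S$ this follows by spreading out $A$. For $p\in S$, a small disc around $o$ maps into a single residue class of the integral moduli space of polarized abelian varieties with a level structure prime to $p$.

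The isomorphisms of Berthelot and Ogus identify the de Rham homology of both $A_x$ and $A_o$ with the crystalline homology of $\bar A$, after extension of scalars. They are compatible with endomorphisms, and their composite is parallel transport; see \cite{BO}, \cite[Section 3]{Og}. Therefore
\[
2^{n+2}\,m\,I(u_v)=\tr(\bar\lambda\cdot\bar\gamma\bar\lambda\bar\gamma^{-1}),
\]
where the bars denote reductions. The right hand side lies in $(\deg\gamma)^{-1}\Z$. Both factors are self-adjoint with square $m$, so positivity of the Rosati form bounds its absolute value by $2^{n+2}m$. This proves (i).

For (ii), decompose the de Rham homology of $A_o$ under the centre of $\End(A_o)\otimes\Q$. The Hodge filtration is the sum of the eigenspaces belonging to a CM type. This type is determined by the Hodge cocharacter, so it is stable under $\Gal(\Qb_p/\Q_p)$ when $\iota(E)\subset\Q_p$. By the Shimura--Taniyama formula \cite[Lemme 5]{Ta}, the variety $\bar A$ is ordinary and the Hodge filtration is one of the two slope components. It is thus preserved by $\bar\lambda$. This means that $u_v\in F^0\calV_o=\omega_o^\perp$.
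\end{proof}

\section{Proofs}

We first turn relations as in Lemma \ref{lem:rel} into height bounds. In dimension two there are exceptional curves, and these are treated by means of the level structure.

\subsection{Interpolation}

Fix a chart. We call an irreducible subvariety $W\subset B$ \emph{transitive} if the Zariski closure of the monodromy group of its smooth locus acts transitively on $\Omega(\C)$.

\begin{proposition}\label{prop:int}
Assume that $B$ is transitive, and let $c_0>0$. There are $c,\kappa>0$ with the following property. Let $D,H\geq2$ be integers, let $x\in B(\Qb)\setminus\{o\}$ and $u\in\Omega(\Qb)$, and let $P$ be a polynomial of degree $\leq2$ over $\Qb$ that does not vanish identically on $\Omega$. Let $\Sigma$ be a set of places at which $x$ is close to $o$. Suppose that $P(u_v)=0$ for all $v\in\Sigma$, and that
\[
\delta_\Sigma(x)\geq h(x)/D,\qquad h(P)\leq H,\qquad h(u)\leq c_0(h(x)+H).
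\]
Then either $h(x)\leq c(DH)^\kappa$, or $r=2$ and some irreducible curve through $o$ and $x$ is not transitive.
\end{proposition}

\begin{proof}
All constants depend only on the chart and on $c_0$. Call a real number \emph{small} if it is at most $c(DH)^\kappa$. Call a finite family of polynomials small if its cardinality, its degrees and the joint height of its coefficients are small. Functions on $B$ are represented by polynomials. We use four standard facts.
\begin{enumerate}
\item[(a)] Sums, products, determinants and iterated derivatives of small size preserve smallness, and so does Taylor expansion up to a small order.
\item[(b)] The solution space of a small homogeneous linear system in a small number of unknowns has a small basis, by Cramer's rule.
\item[(c)] Each irreducible component of the common zero set in $B$ of one or two small functions is cut out, as a set, by small functions. An isolated zero has small height. This follows from the arithmetic B\'ezout theorem and the Chow form; see \cite[Sections 1 and 2]{KPS}.
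\item[(d)] A non-zero function of degree $e$ on $B$ vanishes to order $\ll e$ at each point.
\end{enumerate}

We consider two situations. In the first, $W=B$, $f=0$ and $e=1$, and we use the vector fields $\partial_i$. In the second, $r=2$, and $f$ is a small function of degree $e$ with $f(x)=0$ and $df(x)\neq0$. Then $W$ is the component of $\{f=0\}$ through $x$, and we use the single vector field $(\partial_2f)\partial_1-(\partial_1f)\partial_2$. In both situations $x$ is a smooth point of $W$, and the vector fields annihilate $f$.

\smallskip
\noindent\emph{Claim. If $W$ is transitive, then either $h(x)$ is small, or some small function vanishes at $x$ without vanishing on $W$.}
\smallskip

Let $\calP_k$ be the space of polynomial functions of degree $\leq k$ on $\Omega$, with a basis of standard monomials, and let $\rho=\dim\calP_k\geq k$. Multiplication by $P$ is injective, because $\Omega$ is irreducible. The Hilbert polynomial of $\Omega$ therefore gives
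\[
\dim\calP_k/P\calP_{k-2}\ll\rho/k .
\]
Let $c_1\geq4$ be a fixed integer, to be specified below, and put $N=e\rho$ and $J=c_1DN$. Let $z=\dim W$, and choose $z$ of the $t_i$ that are algebraically independent on $W$. We seek a non-zero polynomial $\sigma$ of degree $\leq N$ in each of these variables, with coefficients in $\calP_k$, such that
\begin{equation}\label{eq:aux}
\sigma(t,Y(t)g)\equiv P(g)\,\zeta(t,g)+f(y(t))\,\eta(t,g)\pmod{(t)^J}
\end{equation}
for $g\in\Omega$. Here $\zeta\in\calP_{k-2}[t]$ and $\eta\in\calP_k[t]$ have degree $<J$ in $t$. The polynomial $\sigma$ has more than $\rho N^z$ coefficients. By (d), the number of linear conditions on them is
\[
\ll e\,(\rho/k)\,J^z\leq \frac{e\,(c_1D)^2}{k}\,\rho N^z .
\]
So a solution exists if $k$ is a large constant multiple of $e(c_1D)^2$. Then $k,\rho,N,J$ are small, and by (a) and (b) we may take $\sigma$ and $\eta$ small.

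The connection induces one on $\mathcal{O}_B\otimes\calP_k$, which becomes ordinary differentiation after the substitution of $Y(t)g$. Let $\calD$ be a product of fewer than $\rho$ of our vector fields, and put $\beta=(\calD\sigma)(x,u)\in\Qb$. The polynomial $\calD\sigma$ is small. It has degree $\ll N$ in the coordinates of $B$, and degree $\leq k\leq N$ in those of $\Omega$. Hence
\begin{equation}\label{eq:height}
h(\beta)+k\,h(u)\leq c_2N\,h(x)+(\text{small}),
\end{equation}
with a constant $c_2$ that does not depend on $c_1$.

Let $v=(q,\iota)\in\Sigma$ and $R=R_q$. Since $P(u_v)=0$, the power series
\[
\varphi(t)=\sigma(t,Y(t)u_v)-f(y(t))\,\eta(t,u_v)
\]
vanishes to order at least $J$ at $0$, by \eqref{eq:aux}. We have $\calD(f\eta)=f\calD\eta$ and $f(x)=0$, so that $\beta=(\calD\varphi)(t(x))$. We bound $\varphi$ on the polydisc of radius $R$, and apply Cauchy's estimates and the Schwarz lemma. As $|t(x)|_v\leq R^2$, we get
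\begin{align*}
|\beta|_v&\leq C_v\max(1,|u|_v)^k\,R^{-\rho}\,\bigl(|t(x)|_v/R\bigr)^{J-\rho}\\
&\leq C_v\max(1,|u|_v)^k\,|t(x)|_v^{J/2-\rho}.
\end{align*}
Outside $S$ we may take $C_v=\max(1,|\sigma|_v,|\eta|_v)\max(1,|f|_v)^{\rho}$. Above $S$ there is an additional factor whose logarithm is small. Thus $\sum_v\log C_v$ is small.

If $\beta\neq0$, then $\sum_{v\in\Sigma}\log|\beta|_v\geq-h(\beta)$. Together with \eqref{eq:height} this yields
\[
(c_1/2-1)N\,h(x)\leq(J/2-\rho)\,\delta_\Sigma(x)\leq c_2N\,h(x)+(\text{small}).
\]
We choose $c_1\geq2c_2+4$ and find that $h(x)$ is small.

Now suppose that $\beta=0$ for every $\calD$. The restriction of $\sigma$ to $W$ is non-zero. Its derivatives of order $<\rho$ span a $\Qb(W)$-subspace that is stable under the connection, because the ambient space has dimension $\rho$. This subspace is the generic fibre of a non-zero flat subbundle on the smooth locus of $W$. The fibre at $x$ is a non-zero space of functions on $\Omega$ that is stable under monodromy. By transitivity it has no common zero. The functions $(\calD\sigma)(x,\cdot)$ all vanish at $u$, so they do not span this fibre. Hence the rank of the matrix of coefficients of the $\calD\sigma$ drops at $x$. One of its minors is the required small function, and the claim is proved.

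We apply the claim with $W=B$. We may assume that it yields a small function $f\neq0$ with $f(x)=0$. If $r=1$, then $h(x)$ is small by (c). Let $r=2$. By (d) we can replace $f$ by a derivative of small order so that also $df(x)\neq0$. Let $W$ be the component of $\{f=0\}$ through $x$.

If $o\notin W$, then (c) gives a small function $f_1$ vanishing on $W$ with $f_1(o)\neq0$. For $v\in\Sigma$ we have
\[
|f_1(o)|_v=|f_1(o)-f_1(x)|_v\leq C_v'\,|t(x)|_v^{1/2},
\]
where $C_v'\geq1$ and $\sum_v\log C_v'$ is small. As $f_1(o)$ has small height, $\delta_\Sigma(x)$ is small, and so is $h(x)$. If $W$ is transitive, we apply the claim again and conclude by (c). In the remaining case $W$ contains $o$ and is not transitive.
\end{proof}

\subsection{Exceptional curves}

We return to the chart $B$ of Lemma \ref{lem:rel}. Parallel transport of the line $\omega$ to $o$ defines a local period map $\pi$ with values in the quadric $\{Q=0\}\subset\mathbb{P}(V_\C)$. It is non-constant by (1). We call the germ of its image at $\omega_o$ the \emph{period germ}. This germ is unchanged when $B$ is replaced by a covering.

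\begin{lemma}\label{lem:germ}
For each $\tau$, only finitely many isometries $\LL_o\otimes\C\to\LL_{o^\tau}\otimes\C$ carry the period germ of $B$ to that of $B^\tau$.
\end{lemma}

\begin{proof}
It suffices to show that the stabilizer of the period germ in $\operatorname{O}(V_\C)$ is finite. This is an algebraic group. Its Lie algebra is contained in the space $\mathfrak{a}$ of those elements of $\so(V_\C)$ whose vector field is tangent to the germ. By analytic continuation, such a field is tangent to the whole period image of the universal covering of $B$. Hence $\mathfrak{a}$ is normalized by the monodromy, and it is an ideal by (1). It is a proper ideal, since $\SO(V_\C)$ is transitive on the quadric, which has dimension $n\geq2$. If $\mathfrak{a}\neq0$, then $n=2$ and $\mathfrak{a}$ is one of the two simple factors. Its orbits are lines. The periods would then span a plane stable under monodromy, contrary to (1).
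\end{proof}

The product $B\times B^\tau$ is a chart with the bundle $\calV\oplus\calV^\tau$ and $\Omega=\Omega_1\times\Omega_1$. It is transitive. We call an irreducible curve $W\subset B\times B^\tau$ \emph{exceptional} if it contains $(o,o^\tau)$, dominates both factors, and is not transitive.

\begin{lemma}\label{lem:exc}
There are only finitely many exceptional curves. The normalization of each has a connected finite \'etale covering $W'$ on which there is a similitude
\[
\psi:\operatorname{pr}_1^*\LL_\Q\longrightarrow\operatorname{pr}_2^*\LL_\Q
\]
of variations of Hodge structure. If $\nu\in\Q_{>0}$ is its multiplier, then $\psi_1=\psi/\sqrt\nu$ is a flat isometry of the de Rham bundles defined over $\Qb$.
\end{lemma}

\begin{proof}
Let $\mathfrak{h}\subset\so_{n+2}\oplus\so_{n+2}$ be the Lie algebra of the Zariski closure of the monodromy of $W$. It surjects onto both factors. Its intersection with the second factor is therefore an ideal. The group belonging to any non-zero ideal of $\so_{n+2}$ is transitive on $\Omega_1$; for $n=2$ this is the action of $\operatorname{SL}_2$ on itself. Since $W$ is not transitive, the intersection is zero, and $\mathfrak{h}$ is the graph of an automorphism.

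This automorphism is induced by an isometry, unless $n=6$ and it turns the standard representation into a half-spin representation. In the latter case $W$ would be transitive, because $\Spin_7$ is transitive on the unit quadric in its spin representation \cite{Ig}.

Choose $W'$ so that the Zariski closure of its monodromy is connected. The two local systems are then absolutely irreducible and isomorphic over $\C$. So the morphisms between them form a one-dimensional $\Q$-vector space, spanned by a similitude $\psi$. Its multiplier is positive, because $\psi$ is a morphism of Hodge structures by the theorem of the fixed part \cite{Sch}. As the connections are regular and defined over $\Qb$, some complex multiple of $\psi$ is algebraic and defined over $\Qb$. The same then holds for the isometry $\psi_1$.

Every branch of $W$ at $(o,o^\tau)$ comes from a point $o'\in W'$, and it lies in the analytic germ
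\[
\{(b,b'):\ \pi^\tau(b')=\psi_1(o')\,\pi(b)\}.
\]
Here $\pi^\tau$ is the local period map of $B^\tau$. This germ has dimension one. By Lemma \ref{lem:germ} there are finitely many possibilities for $\psi_1(o')$, hence for the branch, and hence for $W$.
\end{proof}

\subsection{An auxiliary level structure}\label{sect:level}

Let $\ell$ be an odd prime that splits completely in $E$. For an embedding $j:E\to\Q_\ell$, let $\Lambda_j\subset L\otimes\Z_\ell$ be the intersection with the line in $V_1\otimes\Q_\ell$ on which $E$ acts through $j$. We fix $\ell$ so large that the following conditions hold.
\begin{enumerate}
\item[(A)] The lattice $L\otimes\Z_\ell$ is self-dual, and it is the direct sum of $L(o)\otimes\Z_\ell$ and the $\Lambda_j$. Thus $\Lambda_j\oplus\Lambda_{\bar\jmath}$ is a hyperbolic plane, where $\bar\jmath$ is the complex conjugate of $j$.
\item[(B)] The monodromy group of $C$ modulo $\ell$ contains the image of $\Spin(L)(\F_\ell)$.
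\item[(C)] For every $\tau$, each similitude $\LL_o\otimes\Q\to\LL_{o^\tau}\otimes\Q$ that matches the period germs has a rational multiple inducing an isomorphism $\LL_o\otimes\Z_\ell\to\LL_{o^\tau}\otimes\Z_\ell$.
\end{enumerate}
Condition (B) holds for almost all $\ell$ by (1) and \cite{No}. So does (C), by Lemma \ref{lem:germ}, since the pointed curve in $\Sh$ has finitely many conjugates.

We call $g\in L/\ell L$ \emph{marked} if there is exactly one $j$ such that $g$ has non-zero component in $\Lambda_j/\ell$ and zero component in $\Lambda_{\bar\jmath}/\ell$.

Every $a\in\F_\ell$ is the norm of a marked vector. To see this, take a generator of some $\Lambda_j/\ell$. If $a\neq0$, add a vector of norm $a$ from another hyperbolic plane $\Lambda_i\oplus\Lambda_{\bar\imath}$. If there is no such plane, add one from $L(o)$, which then has rank $n\geq2$.

The group $\Spin(L)(\F_\ell)$ is transitive on the non-zero vectors of any given norm. This follows from Witt's theorem, because the stabilizer of such a vector contains the orthogonal group of a non-degenerate plane, where determinant and spinor norm take all possible pairs of values.

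We now replace $C$ by the connected covering that trivializes $\LL/\ell\LL$, fix a point $o$ above the CM point, and choose the chart $B$ on this covering. Conditions (A) and (C) are unaffected. All fibres of $\LL/\ell\LL$ are now identified with $L/\ell L$. Given a point $x$ of the original curve and a primitive $\lambda\in L(x)$, condition (B) shows that \emph{$x$ has a lift at which $\lambda$ is marked modulo $\ell$.}

\begin{lemma}\label{lem:key}
Let $x\in B(\Qb)$, let $\lambda\in L(x)$ be marked modulo $\ell$, and assume that $\tau(\alpha)\neq\alpha$. Suppose that $(x,x^\tau)$ lies on an exceptional curve, and let $x'\in W'$ be a point above it. Then $\psi(x')\lambda$ and $\lambda^\tau$ are linearly independent in $L(x^\tau)\otimes\Q$.
\end{lemma}

\begin{proof}
Choose $o'\in W'$ above $(o,o^\tau)$. By (C) we may scale $\psi$ so that it is an isomorphism of $\Z_\ell$-local systems. Conjugation by $\tau$ induces an isometry $\tau_*:\LL_o\otimes\Z_\ell\to\LL_{o^\tau}\otimes\Z_\ell$ which intertwines $\gamma$ and $\gamma^\tau$. Put
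\[
\Theta=\psi(o')^{-1}\circ\tau_*,\qquad \gamma'=\psi(o')^{-1}\circ\gamma^\tau\circ\psi(o').
\]
Then $\Theta$ is a similitude of $L\otimes\Z_\ell$, and $\Theta\gamma\Theta^{-1}=\gamma'$.

The map $\gamma'$ is a Hodge automorphism of $V$ that acts on $\omega_o$ by $\tau(\alpha)$. Hence $\tau(\alpha)\in E$, and $\gamma'$ acts on $V_1$ as multiplication by $\tau(\alpha)$. So $\theta=\tau|_E$ is a non-trivial automorphism of $E$. The simple eigenvalue $j(\alpha)$ belongs to $\Lambda_j$ for $\gamma$, and to $\Lambda_{j\theta^{-1}}$ for $\gamma'$. Consequently
\[
\Theta\Lambda_j=\Lambda_{j\theta^{-1}}
\]
for all $j$, and $\Theta$ preserves $L(o)\otimes\Z_\ell$. The permutation $j\mapsto j\theta^{-1}$ has no fixed point and commutes with $j\mapsto\bar\jmath$. Therefore no marked vector is an eigenvector of $\Theta$ modulo $\ell$.

Let $g$ be the constant section of $\LL/\ell\LL$ on $B$ whose value at $x$ is $\lambda$. Its conjugate $g^\tau$ is a section on $B^\tau$, with values $\lambda^\tau$ at $x^\tau$ and $\tau_*g(o)$ at $o^\tau$. If the lemma were false, the sections $\psi g$ and $g^\tau$ would be proportional at $x'$. Since $W'$ is connected, they would be proportional at $o'$. Then the marked vector $g(o)$ would be an eigenvector of $\Theta$.
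\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $F$ be a finite Galois extension of $\Q$ over which the chart $B$ and all the other fixed data are defined, and which contains $E$. There are finitely many products $B\times B^\tau$. For each of their exceptional curves we fix $W'$ and $\psi$.

Around every point $o'\in W'$ above $(o,o^\tau)$ we choose a chart with parameter $t'$, with the bundle $\operatorname{pr}_1^*(\calV\oplus\calV)$, and with the variety $\Omega_2$ of orthonormal pairs of vectors. Since $\SO_{n+2}$ is transitive on $\Omega_2$, these charts are transitive. We take $S$ so large that all these data have good reduction outside $S$ and that Lemmas \ref{lem:prox} and \ref{lem:rel} apply.

Let $x$ be a point with $L(x)\neq0$. Let $\lambda\in L(x)$ be a shortest non-zero vector, and put
\[
m=Q(\lambda),\qquad u=\lambda/\sqrt m,\qquad d=d(x)+1 .
\]
After discarding finitely many points and passing to a suitable lift, we may assume that $x\in B(\Qb)\setminus\{o\}$ and that $\lambda$ is marked modulo $\ell$. We shall prove that
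\begin{equation}\label{eq:goal}
h(x)\ll(d\log2m)^\kappa .
\end{equation}
Lemma \ref{lem:mw} gives $\log2m\ll\log\max(d,h(x))$. So \eqref{eq:goal} implies the first bound of the theorem, and the second then follows from Lemma \ref{lem:mw} again.

We may assume that $h(x)$ exceeds a large constant multiple of $d\log d$. The field $K=F(x,u)$ has degree $\ll d$. We take $K'\supset K$ and divide the places $v=(q,\iota)$ at which $x$ is close to $o$ into classes of three kinds.
\begin{enumerate}
\item[(I)] The places with $q\in S$ are grouped according to $q$ and $\iota|_K$.
\item[(II)] The places with $q=p\notin S$ and $\iota(\alpha)\in\Q_p$ form one class.
\item[(III)] At each remaining place, choose a continuous automorphism $\tau_p$ of $\C_p$ that moves $\iota(\alpha)$. Write $\tau_p\iota=\iota\tau$ with $\tau\in\Gal(K'/\Q)$. These places are grouped according to $\tau|_K$.
\end{enumerate}
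There are $\ll d$ classes. By Lemma \ref{lem:prox}, one class $\Sigma$ satisfies $\delta_\Sigma(x)\gg h(x)/d$. By Lemma \ref{lem:dr}, we have $h(u)\ll h(x)+\log2m$. In each case we use Proposition \ref{prop:int} with $D\asymp d$ and $H\asymp\log2m$.

In case (I), the rational number $a=I(u_v)$ is the same for all $v\in\Sigma$, and it has height $\ll\log2m$ by Lemma \ref{lem:rel}. The polynomial $P=I-a$ does not vanish identically on $\Omega_1$, since $I$ is not a multiple of $Q$. In case (II), we let $P$ be the pairing with a fixed generator of $\omega_o$. In both cases the proposition gives \eqref{eq:goal}.

In case (III), extend $\tau|_K$ to an element $\tau\in\Gal(\Qb/\Q)$. Then $\tau(\alpha)\neq\alpha$. Let $v\in\Sigma$. As $\tau_p$ is an isometry, $x^\tau$ is close to $o^\tau$ at $v$, with the same absolute value of the parameter. As $\tau_p$ is continuous and fixes the rational number $I(u_v)$, we have
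\begin{equation}\label{eq:pair}
I(u_v)=I^\tau\bigl((u^\tau)_v\bigr).
\end{equation}
We apply the proposition to the point $(x,x^\tau)\in B\times B^\tau$, the vector $(u,u^\tau)$, and the polynomial $I(g)-I^\tau(g')$. Either \eqref{eq:goal} holds, or $(x,x^\tau)$ and $(o,o^\tau)$ lie on an irreducible curve that is not transitive. Since $x\neq o$, such a curve dominates both factors, so it is exceptional.

Let $x'\in W'$ lie above $(x,x^\tau)$. The map $W'\to B\times B^\tau$ is finite. Hence at each $v\in\Sigma$ the point $x'$ is congruent to one of the points $o'$, and $\log|t'(x')|_v\asymp\log|t(x)|_v$. We may assume that $x'$ lies in all the charts on $W'$, as this excludes only finitely many points. It has degree $\ll d^2$, and $h(x')\asymp h(x)$. By Lemma \ref{lem:prox}(i), there are a point $o'$ and a subset $\Sigma'\subset\Sigma$ of places at which $x'$ is close to $o'$, such that $\delta_{\Sigma'}(x')\gg h(x')/d$.

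Put $u''=\psi_1(x')^{-1}u^\tau$ and $b=\langle u,u''\rangle$. Then
\[
b^2=\frac{\langle\psi(x')\lambda,\lambda^\tau\rangle^2}{\nu m^2}
\]
is a rational number with denominator $\ll m^2$. The lattice $L(x^\tau)$ is positive definite, so Lemma \ref{lem:key} gives $b^2<1$. Thus $h(b)\ll\log2m$, and we can write
\[
u''=bu+\sqrt{1-b^2}\,u'
\]
with $(u,u')\in\Omega_2(\Qb)$ and $h(u,u')\ll h(x')+\log2m$. Since $\psi_1$ is flat, \eqref{eq:pair} says that
\[
P(g,g')=I(g)-I^\tau\Bigl(\psi_1(o')\bigl(bg+\sqrt{1-b^2}\,g'\bigr)\Bigr)
\]
vanishes at $(u,u')_v$ for all $v\in\Sigma'$. This polynomial has height $\ll\log2m$.

It remains to see that $P$ does not vanish identically on $\Omega_2$. Otherwise we would have $I(g)=I^\tau(\psi_1(o')g'')$ for all $g,g''\in\Omega_1$ with $\langle g,g''\rangle=b$. Any two vectors $g_1,g_2\in\Omega_1$ spanning a non-degenerate plane admit a common such $g''$. So $I$ would be constant on $\Omega_1$, which is false. Proposition \ref{prop:int}, now with $r=1$, gives \eqref{eq:goal}. \qed

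\subsection{Proofs of Theorem \ref{thm:orbits} and Corollary \ref{cor:k3}}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
We follow the Pila--Zannier strategy. Cover $C(\C)$ by finitely many discs and sectors $U$ on which the period map $\pi:U\to\mathbb{P}(V_\C)$ is definable in $\R_{\mathrm{an},\exp}$. This is possible by the nilpotent orbit theorem. Near a puncture with parameter $t$, the Hodge norm differs from a fixed norm by at most a power of $\log|t|^{-1}$; see \cite{Sch} for both facts. At a conjugate of an algebraic point $x$, Liouville's inequality gives $\log|t|^{-1}\ll d(x)\max(1,h(x))$.

Let $\operatorname{rank}L(x)\geq2$. By Theorem \ref{thm:main} and Lemma \ref{lem:mw}, the period of each conjugate of $x$ is orthogonal to two independent vectors of $L$ whose coordinates are $\ll d(x)^\kappa$. Some $U$ contains $\gg d(x)$ of these conjugates. Consider the definable set of all $(\lambda_1,\lambda_2,z)\in V_\R^2\times U$ such that $\lambda_1,\lambda_2$ span a positive definite plane orthogonal to $\pi(z)$. If $d(x)$ is large, the counting theorem \cite[Corollary 7.2]{HP} yields a continuous path in this set along which $(\lambda_1,\lambda_2)$ is semi-algebraic and $z$ is non-constant.

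Along the path, $\pi(z)$ lies in an algebraic family of linear sections of the quadric $\{Q=0\}$. The sections have dimension $n-2$, and the family has at most one parameter. By analytic continuation, the whole period image then lies in a subvariety of dimension at most $n-1$. But the Zariski closure of this image is stable under monodromy, so it is the full quadric by (1). Hence $d(x)$ is bounded. Theorem \ref{thm:main} and Northcott's theorem now give the first assertion.

Any other point $x$ on $Z(m,0)$ has $L(x)$ of rank one. If $m$ is square-free, then $L(x)$ is generated by a vector of norm $m$. So the second assertion follows from the bound for $\det L(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:k3}]
Let $L$ be the generic transcendental lattice with the sign of its form reversed. It has signature $(20-\rho_0,2)$. After a finite covering, the period map takes $C$ to some $X_\Gamma$. It is defined over $\Qb$, because this holds for the period map of polarized K3 surfaces \cite{MP2} and for special subvarieties. Assumptions (1) and (2) are satisfied. By the Lefschetz theorem on $(1,1)$-classes, $L(x)$ is, up to sign, the orthogonal complement of the generic N\'eron--Severi lattice in $\operatorname{NS}(\mathcal{X}_x)$. Thus the Picard number is $\rho_0+\operatorname{rank}L(x)$, and $|\det\operatorname{NS}(\mathcal{X}_x)|\ll\det L(x)$. We conclude by Theorems \ref{thm:main} and \ref{thm:orbits}.
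\end{proof}

\begin{thebibliography}{AGHM}

\bibitem[An1]{An1} \emph{Y. Andr\'e}, $G$-functions and geometry, Aspects of Mathematics \textbf{E13}, Vieweg (1989).

\bibitem[An2]{An2} \emph{Y. Andr\'e}, Th\'eorie des motifs et interpr\'etation g\'eom\'etrique des valeurs $p$-adiques de $G$-fonctions, in: Number theory (Paris, 1992--1993), Cambridge University Press (1995).

\bibitem[AGHM]{AGHM} \emph{F. Andreatta, E. Goren, B. Howard, and K. Madapusi Pera}, Faltings heights of abelian varieties with complex multiplication, Ann. of Math. \textbf{187} (2018), 391--531.

\bibitem[ADEF]{ADEF} \emph{V. Aslanyan, G. A. Dill, S. Eterovi\'c, and G. Fowler}, Generic Zilber--Pink for Shimura varieties, preprint (2026), arXiv:2612.22702.

\bibitem[Bea]{Bea} \emph{A. Beauville}, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. \textbf{1194} (1986), 8--18.

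\bibitem[BO]{BO} \emph{P. Berthelot and A. Ogus}, $F$-isocrystals and de Rham cohomology I, Invent. Math. \textbf{72} (1983), 159--199.

\bibitem[Beu]{Beu} \emph{F. Beukers}, Algebraic values of $G$-functions, J. Reine Angew. Math. \textbf{434} (1993), 45--65.

\bibitem[Bo]{Bo} \emph{R. E. Borcherds}, Automorphic forms with singularities on Grassmannians, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem[Br]{Br} \emph{J. H. Bruinier}, Borcherds products with prescribed divisor, Bull. Lond. Math. Soc. \textbf{49} (2017), 979--987.

\bibitem[CT]{CT} \emph{A. Cadoret and A. Tamagawa}, A uniform open image theorem for $\ell$-adic representations II, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem[DO]{DO} \emph{C. Daw and M. Orr}, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, Duke Math. J. \textbf{174} (2025), 2877--2926.

\bibitem[DOP]{DOP} \emph{C. Daw, M. Orr, and G. Papas}, Some new cases of Zilber--Pink in $Y(1)^3$, preprint (2025).

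\bibitem[De]{De} \emph{P. Deligne}, Le lemme de Gabber, Ast\'erisque \textbf{127} (1985), 131--150.

\bibitem[GR]{GR} \emph{\'E. Gaudron and G. R\'emond}, Polarisations et isog\'enies, Duke Math. J. \textbf{163} (2014), 2057--2108.

\bibitem[HP]{HP} \emph{P. Habegger and J. Pila}, O-minimality and certain atypical intersections, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 813--858.

\bibitem[Ig]{Ig} \emph{J. Igusa}, A classification of spinors up to dimension twelve, Amer. J. Math. \textbf{92} (1970), 997--1028.

\bibitem[KPS]{KPS} \emph{T. Krick, L. M. Pardo, and M. Sombra}, Sharp estimates for the arithmetic Nullstellensatz, Duke Math. J. \textbf{109} (2001), 521--598.

\bibitem[MP1]{MP1} \emph{K. Madapusi Pera}, Integral canonical models for spin Shimura varieties, Compos. Math. \textbf{152} (2016), 769--824.

\bibitem[MP2]{MP2} \emph{K. Madapusi Pera}, The Tate conjecture for K3 surfaces in odd characteristic, Invent. Math. \textbf{201} (2015), 625--668.

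\bibitem[MW]{MW} \emph{D. Masser and G. W\"ustholz}, Endomorphism estimates for abelian varieties, Math. Z. \textbf{215} (1994), 641--653.

\bibitem[No]{No} \emph{M. V. Nori}, On subgroups of $\operatorname{GL}_n(\F_p)$, Invent. Math. \textbf{88} (1987), 257--275.

\bibitem[Og]{Og} \emph{A. Ogus}, $F$-isocrystals and de Rham cohomology II, Duke Math. J. \textbf{51} (1984), 765--850.

\bibitem[OA]{OA} \emph{OpenAI}, Elliptic squares and Zilber--Pink for curves in $\mathcal{A}_2$, and its companion on the quaternionic case, preprints (2026), github.com/openai/math, result 016.

\bibitem[Pa]{Pa} \emph{G. Papas}, The Zilber--Pink conjecture for curves in $Y(1)^3$, preprint (2026), arXiv:2611.39180.

\bibitem[Sch]{Sch} \emph{W. Schmid}, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[SGA]{SGA} \emph{A. Grothendieck}, Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I), Lecture Notes in Math. \textbf{288}, Springer (1972).

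\bibitem[Ta]{Ta} \emph{J. Tate}, Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini, S\'eminaire Bourbaki, Expos\'e 352 (1968/69).

\bibitem[Za]{Za} \emph{Yu. G. Zarhin}, Hodge groups of K3 surfaces, J. Reine Angew. Math. \textbf{341} (1983), 193--220.

\end{thebibliography}
\end{document}
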